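\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Py}{\mathcal{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ep}{\varepsilon}
\newcommand{\prok}{d_{\mathrm{P}}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\UW}{UW}

\title[Ricci curvature and Gaussian domination]{Positive Ricci curvature does not imply Gaussian domination}
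\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Caffarelli's contraction theorem has no analogue under a lower Ricci curvature bound, even if the Lipschitz constant is arbitrary and the source is infinite-dimensional. For every $n\ge5$ we construct metrics on $S^n$ with $\Ric\ge n-1$ whose limit belongs to no Gaussian pyramid. In particular, E.~Milman's contraction conjecture for these spheres fails with every constant. A generic Ricci limit space, with no bound on the dimension, has the same property. The obstruction is a new inequality between the metric and the topological dimension of Lipschitz images of Gaussian spaces. As an application, we obtain spheres with $\Ric\ge1$ and diverging dimension whose box distance from every metric transformed Gaussian pyramid tends to the largest possible value.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
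\tableofcontents

\section{Introduction}

A metric measure space dominates another if there is a measure-preserving $1$-Lipschitz map from the first to the second. Gromov \cite[Chapter $3\frac12_+$]{Grmv} used this order to compactify the space of metric measure spaces. The points of the compactification are called pyramids, and they serve as limits of manifolds whose dimensions diverge.

The limits that have been computed for the classical families are built from Gaussian spaces. This was shown for spheres and projective spaces with the Euclidean distance, and for certain Stiefel manifolds, by Shioya and Takatsu \cite{MMG,ST}. Kazukawa \cite{K} obtained the case of the Riemannian distance on spheres and projective spaces from his theory of metric transformations. Recently Cacciatori, Shioya, Ursino, and Yokota \cite{CSUY} treated the compact classical groups. At the relevant scale, the Ricci curvature of these spheres, projective spaces, and groups has a uniform positive lower bound. Such a bound implies the Gaussian isoperimetric inequality \cite{BL}. For a weighted Euclidean space it implies domination by a Gaussian space, by Caffarelli's contraction theorem \cite{Caf}. It is therefore natural to ask whether the Gaussian pyramid, enlarged by a constant factor if necessary, contains all manifolds with $\Ric\ge1$.

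The sharp equidimensional form of this question is due to E.~Milman \cite{Mil}. He conjectured that the unit sphere dominates $(S^n,g)$ whenever $\Ric_g\ge n-1$, and proposed a similar statement for weighted metrics on $\R^n$. The conjecture for spheres holds for $n=2$, by Aryan, Han, and Zhu \cite{AHZ}. It fails for $n\ge4$, by Aryan \cite{A}, and for $n=3$, by Lin, Wang, and Xu (see \cite{A}). These counterexamples exclude the Lipschitz constant $1$ by comparing eigenvalues. Dudarov and Mikulincer \cite{DM} found a weighted plane satisfying $\mathrm{CD}(1/2,\infty)$ that is not a Lipschitz image of the two-dimensional Gaussian space. None of these results decides the question above. Indeed, when the dimension of the source is unrestricted, eigenvalue comparison gives nothing beyond the spectral gap. On the positive side, infinite-dimensional sources have been used for Euclidean targets in \cite{MS}, and Lipschitz transport maps on manifolds have been constructed under bounds on the full curvature tensor in \cite{FMS}.

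In this paper we answer the question in the negative, already in a fixed dimension and on a fixed manifold. Riemannian manifolds carry the normalized volume measure unless a weight is specified. The remaining terminology is recalled in Section 2.

\begin{dfn}
Let $\G_\lambda:=\Py\Gamma^\infty_{\lambda^2}$ be the Gaussian pyramid with variance $\lambda^2$. The \emph{Gaussian constant} of a metric measure space $X$ is
\[
\Lambda(X):=\inf\{\lambda>0\mid X\in\G_\lambda\}\in[0,+\infty].
\]
\end{dfn}

Our main results are the next two theorems.

\begin{thm}\label{sphere}
For every $n\ge5$ there exist smooth Riemannian metrics $g_i$ on $S^n$ with $\Ric_{g_i}\ge n-1$ such that $(S^n,g_i)$ converges in the measured Gromov--Hausdorff sense to a space $X$ with
\[
\Lambda(X)=+\infty.
\]
The space $X$ is the closed unit ball of $\R^3$, with a distance bi-Lipschitz equivalent to the Euclidean one and a measure of bounded density.
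\end{thm}

\begin{cor}\label{milman}
For these metrics we have $\Lambda(S^n,g_i)\to+\infty$. Let $T_i$ be a measure-preserving map to $(S^n,g_i)$ from the unit sphere $S^n$, from a standard Gaussian space of any dimension, or from the Wiener space with its Cameron--Martin distance. Then the Lipschitz constant of $T_i$ diverges as $i\to\infty$.
\end{cor}

For weighted manifolds the failure occurs arbitrarily close to any given space of dimension at least three, and a lower bound on sectional curvature does not prevent it. For a weight $e^{-\phi}$ and $q\in(0,+\infty]$, put
\[
\Ric^q_{g,\phi}:=\Ric_g+\nabla^2\phi-\frac1q\,d\phi\otimes d\phi.
\]
On a closed $n$-manifold, $\Ric^q_{g,\phi}\ge K$ is the curvature-dimension condition $\mathrm{CD}(K,n+q)$.

\begin{thm}\label{weighted}
Let $M=(M,g,e^{-\phi}\vol_g)$ be a closed weighted manifold of dimension at least $3$. Suppose that $\Ric^q_{g,\phi}>K$ and $\sec_g>\kappa$, where $q\in(0,+\infty]$ and $K,\kappa\in\R$. Then for any $\ep>0$ there exist smooth pairs $(g_i,\phi_i)$ on $M$ satisfying the following.
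\begin{enumerate}
\item $\Ric^q_{g_i,\phi_i}>K$, $\sec_{g_i}>\kappa$, and $g\le g_i\le(1+\ep)g$.
\item With normalized measures, $(M,g_i,e^{-\phi_i}\vol_{g_i})$ converges in the measured Gromov--Hausdorff sense to a space $X$ with $\square(X,M)<\ep$ and $\Lambda(X)=+\infty$.
\end{enumerate}
\end{thm}

\begin{cor}\label{generic}
Let $\mathcal R_K$ be the $\square$-closure of the set of closed Riemannian manifolds of all dimensions with $\Ric>K$. The spaces with $\Lambda=+\infty$ form a dense $G_\delta$ subset of $\mathcal R_K$.
\end{cor}

Both theorems rest on the following obstruction, which involves no curvature. We write $U_r(A)$ for the open $r$-neighborhood of $A$ and $\UW_d$ for the Urysohn $d$-width.

\begin{thm}\label{obst}
Let $X$ be a compact metric measure space and $d\ge1$ an integer. Assume the following two conditions.
\begin{enumerate}
\item There exist $s>d$ and $C>0$ such that $m_X(U_r(x))\le Cr^s$ for all $x\in X$ and $r>0$.
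\item For every $r>0$ there exist a closed, possibly empty, set $Z\subset X$ and a number $\sigma>d+1$ such that $m_X(U_t(Z))=O(t^\sigma)$ as $t\to0$ and $\UW_d(X_0)<r$ for all compact $X_0\subset X\setminus Z$.
\end{enumerate}
Then $\Lambda(X)=+\infty$.
\end{thm}

With $Z=\emptyset$, this says that in a Gaussian pyramid the exponent $s$ in (1) cannot exceed the covering dimension. The set $Z$ allows us to apply it to manifolds. If the density of the measure vanishes at a point, to however small a positive order, then a Lipschitz map from a Gaussian space treats that point as a hole. A dense set of such points thus lowers the topological dimension in effect, while leaving the dimension of the measure unchanged. In dimension at least three, a conical point has enough curvature to permit such a zero.

\begin{rem}
Theorem \ref{obst} is in the spirit of Gromov's waist theorem \cite{Gw}, which finds a large fiber of any continuous map from a Gaussian space to $\R^d$. We need polyhedral targets and maps that are undefined on a thin set. For this we combine random simplices with the argument of \v Zivaljevi\'c and Vre\'cica \cite{ZV} for the colored Tverberg theorem. Small warped sphere factors over conical points, and the repetition of a local modification along a dense set, were used by Hupp, Naber, and Wang \cite{HNW} and by Zhou \cite{Zh} to construct Ricci limit spaces that are nowhere manifolds. Our modification leaves the topology and the bi-Lipschitz class unchanged.

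We do not know whether Theorem \ref{sphere} has an analogue for $n=3,4$, or for unweighted manifolds with $\sec\ge1$.
\end{rem}

\subsection*{Application}
The round spheres with $\Ric=1$ converge weakly to $\G_1$ \cite[Theorem 1.7]{K}. For other metrics with $\Ric\ge1$ one might still hope for an approximate domination, or for a domination with some modulus of continuity $F$. The latter is expressed by the metric transformed pyramid $F(\G_1)$ of \cite{K}. The next theorem excludes both. Recall that the box distance never exceeds $1$.

\begin{thm}\label{high}
There exist smooth Riemannian metrics $h_n$ on $S^n$, $n\ge2$, with $\Ric_{h_n}\ge1$ such that
\[
\lim_{n\to\infty}\square\bigl((S^n,h_n),F(\G_1)\bigr)=1
\]
for every continuous nondecreasing metric preserving function $F$.
\end{thm}

\section{Preliminaries}

We fix notation and collect the known results that will be used. Our reference for metric measure geometry is \cite{MMG}. All manifolds are connected.

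\subsection{Metric measure spaces and box distance}
An \emph{mm-space} $X=(X,d_X,m_X)$ is a complete separable metric space with a Borel probability measure, and is identified with the support of that measure. Let $\X$ be the set of isomorphism classes of mm-spaces. We write $Y\prec X$ if some $1$-Lipschitz map $X\to Y$ pushes $m_X$ forward to $m_Y$.

\begin{dfn}[Box distance]
The number $\square(X,Y)$ is the infimum of all $\ep\ge0$ with the following property. There are Borel maps $\varphi\colon[0,1)\to X$ and $\psi\colon[0,1)\to Y$ pushing the Lebesgue measure to $m_X$ and $m_Y$, and a Borel set $I_0$ of measure at least $1-\ep$, such that
\[
|d_X(\varphi(s),\varphi(t))-d_Y(\psi(s),\psi(t))|\le\ep\qquad(s,t\in I_0).
\]
\end{dfn}

The metric space $(\X,\square)$ is complete. Measured Gromov--Hausdorff convergence implies $\square$-convergence, and so does weak convergence of measures on a fixed space. Let $\prok$ denote the Prokhorov distance.

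\begin{lem}[\cite{Lo}]\label{GP}
If $\square(X,Y)<\zeta$, then $X$ and $Y$ embed isometrically in a common metric space in which $\prok(m_X,m_Y)<\zeta$.
\end{lem}

\subsection{Gaussian pyramids}
A \emph{pyramid} is a nonempty $\square$-closed subset of $\X$ that is directed and downward closed for $\prec$. An example is $\Py X:=\{Y\mid Y\prec X\}$. Let $\gamma^N$ be the standard Gaussian measure on $\R^N$, let $\Gamma^N_{\lambda^2}:=(\R^N,\lambda|\cdot|,\gamma^N)$, and put
\[
\G_\lambda:=\overline{\bigcup_{N}\Py\Gamma^N_{\lambda^2}}^{\,\square}.
\]
These pyramids increase with $\lambda$ and are rescalings of one another. Hence:
\begin{itemize}
\item[(G1)] If there is a measure-preserving $L$-Lipschitz map $X\to Y$, then $\Lambda(Y)\le L\Lambda(X)$.
\item[(G2)] The function $\Lambda$ is lower semicontinuous on $(\X,\square)$.
\end{itemize}

A continuous nondecreasing function $F\colon[0,+\infty)\to[0,+\infty)$ is \emph{metric preserving} if it is subadditive and $F^{-1}(0)=\{0\}$. Following \cite{K}, we set
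\[
F(X):=(X,F\circ d_X,m_X),\qquad F(\Py):=\overline{\bigcup_{X\in\Py}\Py F(X)}^{\,\square}.
\]
By \cite[Theorem 1.2]{K} with $F_n=F$, the spaces $F(\Gamma_1^N)$ converge weakly to $F(\G_1)$. Thus
\begin{equation}\label{FG}
F(\G_1)=\overline{\bigcup_N\Py F(\Gamma^N_1)}^{\,\square}.
\end{equation}

\subsection{Urysohn width}

\begin{dfn}[Urysohn width]
For a compact metric space $X_0$, the width $\UW_d(X_0)$ is the infimum of all $r>0$ such that some continuous map from $X_0$ to a finite simplicial complex of dimension at most $d$ has all fibers of diameter at most $r$.
\end{dfn}

\begin{lem}\label{nerve}
If $\UW_d(X_0)<r$, then every sufficiently small $\eta>0$ has the following property. For any metric space $E\supset X_0$, there is a continuous map from $U_\eta(X_0)\subset E$ to a finite complex of dimension at most $d$ whose fibers have diameter less than $r$.
\end{lem}

\begin{proof}
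Pull back a fine closed cover of the target complex. This gives a finite cover of $X_0$ by compact sets $C_j$ of diameter less than $r$, with multiplicity at most $d+1$. For small $\eta$ we have $\diam C_j+2\eta<r$, and no point of $X_0$ lies within $2\eta$ of $d+2$ of the sets $C_j$. The sets $U_\eta(C_j)\subset E$ then have multiplicity at most $d+1$. A partition of unity gives the required map to their nerve.
\end{proof}

\subsection{Deleted joins}
The \emph{$p$-fold deleted join} of a simplicial complex $\Sigma$ is the subcomplex of the join $\Sigma^{*p}$ formed by $p$-tuples of pairwise disjoint, possibly empty, faces. The group $\Z/p$ acts on it by cyclic permutation. This construction commutes with joins, and the join of an $a$-connected and a $b$-connected complex is $(a+b+2)$-connected; see \cite{Mat}.

\begin{thm}[\cite{BLVZ,ZV}]\label{chess}
The $p$-fold deleted join of a set of $2p-1$ points, that is, the $p\times(2p-1)$ chessboard complex, is $(p-2)$-connected.
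\end{thm}

\begin{thm}[\cite{Dold}]\label{dold}
There is no equivariant continuous map from a $k$-connected $\Z/p$-complex to a finite free $\Z/p$-complex of dimension at most $k$.
\end{thm}

\section{A dimension obstruction to Gaussian domination}

This section is devoted to Theorem \ref{obst}. The proof needs one topological and one probabilistic lemma.

\subsection{Coincidences of simplices}
For a prime $p\ge3$, let $\Sigma_0$ be the join of $d+1$ sets of $2p-1$ points each, and let $\Sigma$ be the cone over $\Sigma_0$. These complexes have dimensions $d$ and $d+1$, and each has $J:=(2p-1)^{d+1}$ maximal simplices.

\begin{lem}[cf.~\cite{ZV}]\label{tverberg}
Let $f$ be a continuous map from $\Sigma$ to a finite complex $\Delta$ of dimension at most $d$. Then $\Sigma_0$ has $p-1$ pairwise disjoint $d$-simplices whose images under $f$ have a common point.
\end{lem}

\begin{proof}
The $p$-fold deleted join of $\Sigma$ is the join of $d+1$ chessboard complexes and a set of $p$ points. By Theorem \ref{chess}, it is $((d+1)p-1)$-connected. The map $f^{*p}$ sends it equivariantly to $\Delta^{*p}$, which has dimension at most $(d+1)p-1$.

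Suppose that the image contains no fixed point. Since $p$ is prime and the image is compact, it lies in a free invariant subcomplex of an iterated barycentric subdivision of $\Delta^{*p}$. This contradicts Theorem \ref{dold}.

The fixed points have the form $\frac1py\oplus\dots\oplus\frac1py$. Hence there are $p$ pairwise disjoint faces of $\Sigma$ whose images contain a common point $y$. At least $p-1$ of them miss the apex. Each of the $d+1$ sets has more than $p-1$ points, so these faces can be enlarged to pairwise disjoint $d$-simplices of $\Sigma_0$.
\end{proof}

\subsection{Random spheres}
A \emph{random $k$-sphere} in $\R^N$ is the set $\{\sum_{i=0}^k\theta_iG_i\mid\theta\in S^k\}$, where $G_0,\dots,G_k$ are independent with law $\gamma^N$. It is essential that the constant in the next lemma does not depend on $N$.

\begin{lem}\label{hit}
Let $k,l\ge1$ be integers, $\tau>kl$, and $\ep>0$. There is a constant $C=C(k,l,\tau,\ep)$ with the following property. If $\mathbf S_1,\dots,\mathbf S_l$ are independent random $k$-spheres in $\R^N$ and $u\colon(\R^N)^l\to[0,+\infty)$ is $1$-Lipschitz, then
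\[
\mathbb P(u\text{ has a zero on }\mathbf S_1\times\dots\times\mathbf S_l)\le\ep+Ct^{-\tau}\gamma^{Nl}(\{u<t\})\qquad(0<t\le1).
\]
\end{lem}

\begin{proof}
Give $Q:=(S^k)^l$ its normalized volume, and parametrize the product of the random spheres by
\[
\Phi(\theta):=\Bigl(\sum_{i=0}^k\theta_{j,i}G_{j,i}\Bigr)_{j=1}^l,\qquad\theta\in Q.
\]
Each $\Phi(\theta)$ has law $\gamma^{Nl}$. Let $\xi=(\xi_j)$ be a unit tangent vector at $\theta$. Since $\xi_j\perp\theta_j$, the Gaussian vector $\partial_\xi\Phi$ is independent of $\Phi(\theta)$, and its covariance is at most the identity. If $u$ is smooth, it follows that $\partial_\xi(u\circ\Phi)$, conditioned on $\Phi(\theta)$, is a centered Gaussian variable of variance at most $1$.

Choose $b>kl$ so large that $\alpha:=1-kl/b$ satisfies $kl/\alpha\le\tau$. Morrey's inequality on $Q$ bounds the $\alpha$-H\"older seminorm:
\begin{equation}\label{morrey}
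\mathbb E\,[u\circ\Phi]_\alpha^b\le C'\,\mathbb E\int_Q|\nabla(u\circ\Phi)|^b\le C''(k,l,b).
\end{equation}
By mollification and Fatou's lemma, the resulting bound holds for every $1$-Lipschitz $u$. So there is $H=H(k,l,\tau,\ep)\ge1$ with $\mathbb P([u\circ\Phi]_\alpha>H)\le\ep$.

If $u\circ\Phi$ has a zero and $[u\circ\Phi]_\alpha\le H$, then $\{u\circ\Phi<t\}$ contains a ball of radius $(t/H)^{1/\alpha}$. It therefore has volume at least $t^\tau/C$. The expected volume of this set is $\gamma^{Nl}(\{u<t\})$, and Markov's inequality gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{obst}}

\begin{proof}[Proof of Theorem \ref{obst}]
Suppose that $\Lambda(X)<+\infty$. The hypotheses are preserved by scaling, so we may assume $X\in\G_1$. Since $s>d$, we can choose a prime $p\ge3$ and a number $\tau$ such that
\begin{equation}\label{exponent}
dl<\tau<s(l-1),\qquad\text{where }l:=p-1.
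\end{equation}
Let $\Sigma_0,\Sigma,J$ be as in Subsection 3.1, and let $C_0:=C(d,l,\tau,1/(4J^l))$ be given by Lemma \ref{hit}.

Fix $r\in(0,1]$, and take $Z$ and $\sigma$ as in (2). Choose $\sigma'\in(d+1,\sigma)$ and put $C_1:=C(d+1,1,\sigma',1/(8J))$. Choose $t\in(0,1]$ so small that $X_0:=X\setminus U_t(Z)$ is nonempty and
\begin{equation}\label{tchoice}
C_1t^{-\sigma'}m_X(U_{4t}(Z))\le\frac1{8J}.
\end{equation}
Take $\eta\in(0,t)$ as in Lemma \ref{nerve} for $X_0$ and $r$.

Let $0<\zeta<\min\{\eta/2,r\}$. By $X\in\G_1$ and Lemma \ref{GP}, there are a metric space $E\supset X$, an integer $N$, and a $1$-Lipschitz map $T\colon\R^N\to E$ with
\[
\prok(T_*\gamma^N,m_X)<\zeta.
\]
Let $\Psi\colon U_\eta(X_0)\to\Delta$ be the map given by Lemma \ref{nerve}. Attach independent vectors $G_v$ of law $\gamma^N$ to the vertices $v$ of $\Sigma$. In barycentric coordinates, define a random continuous map $\Xi\colon\Sigma\to\R^N$ by
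\[
\Xi\Bigl(\sum_va_vv\Bigr):=\Bigl(\sum_va_v^2\Bigr)^{-1/2}\sum_va_vG_v.
\]
It sends each $k$-simplex into a random $k$-sphere. Pairwise disjoint simplices give independent spheres.

\begin{claim}\label{avoid}
If $\zeta$ is small enough, then $T(\Xi(\Sigma))\subset U_\eta(X_0)$ with probability at least $1/2$.
\end{claim}

\begin{proof}
Consider the $1$-Lipschitz functions
\[
u_1(x):=(\eta-d_E(Tx,X))_+,\qquad u_2(x):=(d_E(Tx,Z)-2t)_+,
\]
where $u_2$ is omitted if $Z=\emptyset$. If both are positive at $x$, then a point of $X$ nearest to $Tx$ lies in $X_0$, and $Tx\in U_\eta(X_0)$. The Prokhorov bound gives
\[
\gamma^N(\{u_1<\eta/2\})\le\zeta,\qquad\gamma^N(\{u_2<t\})\le m_X(U_{4t}(Z))+\zeta.
\]
Apply Lemma \ref{hit} to both functions on each of the $J$ maximal simplices of $\Sigma$. By \eqref{tchoice}, the probability that $u_1$ or $u_2$ has a zero on $\Xi(\Sigma)$ is at most
\[
\frac38+JC_1\bigl((\eta/2)^{-\sigma'}+t^{-\sigma'}\bigr)\zeta.
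\]
This is at most $1/2$ for small $\zeta$.
\end{proof}

On the event of Claim \ref{avoid}, Lemma \ref{tverberg} applies to $\Psi\circ T\circ\Xi$. The fibers of $\Psi$ have diameter less than $r$. Hence there are pairwise disjoint $d$-simplices $e_1,\dots,e_l$ of $\Sigma_0$ such that the $1$-Lipschitz function
\[
u_3(x_1,\dots,x_l):=\frac12\Bigl(\max_jd_E(Tx_1,Tx_j)-r\Bigr)_+
\]
has a zero on $\Xi(e_1)\times\dots\times\Xi(e_l)$. There are at most $J^l$ such tuples, so for one fixed tuple this happens with probability at least $1/(2J^l)$. Lemma \ref{hit} and Fubini's theorem yield
\[
\frac1{4J^l}\le C_0r^{-\tau}\gamma^{Nl}(\{u_3<r\})\le C_0r^{-\tau}\Bigl(\sup_{y\in E}T_*\gamma^N(U_{3r}(y))\Bigr)^{l-1}.
\]
The set $X\cap U_{4r}(y)$ is contained in a ball of $X$ of radius $8r$. By (1), the supremum is therefore at most $C(8r)^s+\zeta$. Letting $\zeta\to0$, we obtain
\[
\frac1{4J^l}\le C_0r^{-\tau}\bigl(C(8r)^s\bigr)^{l-1}.
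\]
The constants $J,C_0,C$ do not depend on $r$. As $r\to0$, this contradicts \eqref{exponent}.
\end{proof}

We say that a nonnegative function $w$ on a Riemannian manifold \emph{vanishes to positive order} at $z$ if $w\le Cd(z,\cdot)^a$ almost everywhere near $z$, for some $C,a>0$.

\begin{cor}\label{zeros}
Let $M$ be a compact Riemannian manifold of dimension $n\ge2$, possibly with boundary. Let $\nu$ be a probability measure on $M$ whose density is bounded and vanishes to positive order at each point of a dense set. Then $\Lambda(M,d',\nu)=+\infty$ for every distance $d'$ bi-Lipschitz equivalent to the Riemannian one.
\end{cor}

\begin{proof}
By (G1), it is enough to treat the Riemannian distance. We apply Theorem \ref{obst} with $d=n-1$. Condition (1) holds with $s=n$.

Given $r>0$, triangulate $M$ with simplices of diameter less than $r/3$. Let $Z$ consist of one point of the dense set in the interior of each $n$-simplex. Since $Z$ is finite, $\nu(U_t(Z))=O(t^\sigma)$ for some $\sigma>n$. Radial projection in each simplex maps $M\setminus Z$ continuously to the $(n-1)$-skeleton and moves points by less than $r/3$. Thus (2) holds with the set $Z\cap\supp\nu$.
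\end{proof}

\section{Densities with a dense set of zeros}

In this section we produce measures as in Corollary \ref{zeros} under curvature bounds, and deduce Theorem \ref{weighted}.

Let $B$ be a manifold without boundary of dimension $n\ge3$. Metrics on $B$ need not be complete. Fix $q\in(0,+\infty]$ and $K,\kappa\in\R$. We call a smooth triple $(g,\phi,v)$, consisting of a metric and two functions, \emph{admissible} if at every point
\[
\Ric^q_{g,\phi}>K,\qquad\sec_g>\kappa,\qquad\nabla^2v>0.
\]
The function $v$ is needed only in Section 6. Everything below remains valid for pairs $(g,\phi)$ if all references to $v$ are deleted. We abbreviate $du\otimes du$ to $du^2$.

\subsection{One zero}
Let $(g,\phi,v)$ be admissible, let $z\in B$, and put $r:=d_g(z,\cdot)$. Take a relatively compact normal ball about $z$, of radius at most $1/2$, on which $r$ is convex. Let $\chi\colon B\to[0,1]$ be smooth, compactly supported in this ball, and equal to $1$ near $z$. Put $L:=\max_{\supp\chi}|dv|$. For $a>0$ and $s\in[0,1/2]$, set $\rho:=\sqrt{r^2+s^2}$, $h:=\chi\rho$, and
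\begin{equation}\label{modif}
g':=g+a\,dh^2,\qquad\phi':=\phi-\frac a2\chi\log\rho,\qquad v':=v+aLh.
\end{equation}
Note that $g'\ge g$, $\phi'\ge\phi$, and $v'\ge v$, and that $|dh|$ is bounded uniformly in $s$.

\begin{lem}\label{one}
There is $a_0>0$ such that, for every $a\in(0,a_0]$, the triple $(g',\phi',v')$ is admissible on $B$ for all $s\in(0,1/2]$, and on $B\setminus\{z\}$ for $s=0$.
\end{lem}

\begin{proof}
The constants below are independent of $s$ and of $a\le1$. The strict inequalities for $(g,\phi,v)$ hold with a uniform margin on $\supp\chi$. Outside any fixed neighborhood of $z$, the modification is $O(a)$ in $C^2$. It is thus enough to work where $\chi=1$. There $h=\rho$, $|d\rho|\le1$, and $H:=\nabla^2\rho\ge0$.

The metric $g'$ is induced on the graph of $\sqrt a\,\rho$ in $B\times\R$. Put $b:=a/(1+a|d\rho|^2)$. The Gauss equation and the formula for the connection of a graph read
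\begin{align}
R'(\xi,\eta,\eta,\xi)&=R(\xi,\eta,\eta,\xi)+b\bigl(H(\xi,\xi)H(\eta,\eta)-H(\xi,\eta)^2\bigr),\label{gauss}\\
\nabla_{g'}^2u&=\nabla^2u-b\langle d\rho,du\rangle H.\label{hess}
\end{align}
Since $H\ge0$, they give $\sec_{g'}\ge\sec_g-Ca$ and
\[
\nabla_{g'}^2v'=\nabla^2v+b\bigl(L-\langle d\rho,dv\rangle\bigr)H\ge\nabla^2v.
\]

It remains to estimate the weighted Ricci tensor. From $\nabla^2(\rho^2/2)=g+O(r^2)$ we get $H=\rho^{-1}(g-d\rho^2)+O(\rho)$. Therefore
\begin{align*}
(\tr H)H-H^2&=\rho^{-2}\bigl((n-1-|d\rho|^2)g-(n-2)\,d\rho^2\bigr)+O(1),\\
-\tfrac12\nabla^2\log\rho&=\rho^{-2}\bigl(d\rho^2-\tfrac12g\bigr)+O(1).
\end{align*}
Take the $g'$-trace of \eqref{gauss}, and apply \eqref{hess} to $\phi'$. Using $g'=g+O(a)$, $b=a+O(a^2)$, and $d\phi'=d\phi+O(a/\rho)$, we find
\[
\Ric^q_{g',\phi'}=\Ric^q_{g,\phi}+\frac a{\rho^2}\Bigl[\bigl(n-\tfrac32-|d\rho|^2\bigr)g-(n-3)\,d\rho^2\Bigr]+O\Bigl(\frac a\rho+\frac{a^2}{\rho^2}\Bigr).
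\]
Since $n\ge3$ and $|d\rho|\le1$, the tensor in square brackets is at least $g/2$. For small $a$ we conclude that
\[
\Ric^q_{g',\phi'}\ge\Ric^q_{g,\phi}+a\Bigl(\frac1{4\rho^2}-\frac C\rho\Bigr)g\ge\Ric^q_{g,\phi}-C^2a\,g.
\]
All three strict inequalities thus persist when $a$ is small.
\end{proof}

\subsection{Proof of Theorem \ref{weighted}}

\begin{prop}\label{dense}
Let $(g,\phi,v)$ be admissible on $B$, assume that $\mu:=e^{-\phi}\vol_g$ is finite, and let $\ep\in(0,1)$. There exist admissible triples $(g_i,\phi_i,v_i)$, each equal to $(g,\phi,v)$ outside a compact set, and a function $w$ such that the following hold.
\begin{enumerate}
\item $g\le g_i\le(1+\ep)g$ and $v_i\ge v$.
\item $e^{-\phi_i}\vol_{g_i}$ converges to $w\mu$ in total variation.
\item $0<w\le(1+\ep)^{n/2}$ almost everywhere, and $\int w\,d\mu\ge(1-\ep)\mu(B)$.
\item $w$ vanishes to positive order at each point of a dense subset of $B$.
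\end{enumerate}
\end{prop}

\begin{proof}
Let $z_1,z_2,\dots$ be a dense sequence of distinct points. We define admissible triples $(\bar g_j,\bar\phi_j,\bar v_j)$ on $B_j:=B\setminus\{z_1,\dots,z_j\}$, starting with $(g,\phi,v)$ for $j=0$. The $j$th triple is obtained from the preceding one by \eqref{modif} on $B_{j-1}$, with $z=z_j$ and $s=0$. Denote the data used by $\chi_j$, $h_j$, and $a_j$. We take $a_j>0$ so small that Lemma \ref{one} applies and
\[
a_j\,dh_j^2\le2^{-j}\ep\,g,\qquad\int(\bar\phi_j-\bar\phi_{j-1})\,d\mu\le2^{-j}\ep\,\mu(B),
\]
where the first inequality is required for all $s\in[0,1/2]$.

Off the countable set $\{z_j\}$, the tensors $\bar g_j$ increase to a limit that is at most $(1+\ep)g$. The functions $\bar\phi_j-\phi$ are nonnegative and increase to a limit with integral at most $\ep\mu(B)$. By dominated convergence, $e^{-\bar\phi_j}\vol_{\bar g_j}$ converges in total variation to a measure $w\mu$ that satisfies (3). Near $z_j$ we have
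\[
w\le(1+\ep)^{n/2}e^{\phi-\bar\phi_j}\le C_j\,d_g(z_j,\cdot)^{a_j/2},
\]
which proves (4).

We now smooth the $i$th triple. Choose pairwise disjoint neighborhoods $O_j$ of $z_j$, $j\le i$, of total $\mu$-measure less than $1/i$, such that $O_j$ misses $\supp\chi_{k}$ for $j<k\le i$. On $O_j$ the $i$th triple equals the $j$th. Using a fixed cutoff function supported in $O_j$ and equal to $1$ near $z_j$, interpolate linearly between this triple and the version of it given by \eqref{modif} with $s>0$.

Where the cutoff equals $1$, the result is smooth and admissible by Lemma \ref{one}. The transition region has compact closure in $O_j\setminus\{z_j\}$. There the result converges smoothly to the $j$th triple as $s\to0$, so it is admissible for small $s$. This defines $(g_i,\phi_i,v_i)$ satisfying (1) and $\phi_i\ge\phi$. The densities with respect to $\mu$ are uniformly bounded and have been changed only on a set of measure less than $1/i$. Hence (2) holds.
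\end{proof}

\begin{proof}[Proof of Theorem \ref{weighted}]
Apply Proposition \ref{dense} to the pair $(g,\phi)$ on $M$ with a small $\ep'\le\ep$. By the Arzel\`a--Ascoli theorem, a subsequence of the distances $d_{g_i}$ converges uniformly to a distance $d'$ with $d_g\le d'\le(1+\ep')d_g$. Let $X$ be $M$ with the distance $d'$ and the normalization of $w\mu$. This is the measured Gromov--Hausdorff limit of the subsequence, and $\Lambda(X)=+\infty$ by Corollary \ref{zeros}. By Proposition \ref{dense} (3), $m_X$ tends to $m_M$ in total variation as $\ep'\to0$. Thus $\square(X,M)<\ep$ for small $\ep'$.
\end{proof}

\section{Collapsing spheres}

We now replace the weight by a small sphere factor. This will prove Theorem \ref{sphere} and Corollaries \ref{milman} and \ref{generic}. When the boundary is empty, the next lemma is the usual warped product construction.

\begin{lem}\label{close}
Let $(B,g)$ be a Riemannian manifold, $q\ge2$ an integer, and $\theta$ a smooth function such that $D:=\{\theta\ge0\}$ is compact and connected. Put $f:=\sqrt\theta$ on $D$ and assume the following.
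\begin{enumerate}
\item On $\{\theta=0\}$ we have $d\theta\ne0$, and $\nabla^2\theta$ is negative definite on $\ker d\theta$.
\item On $\{\theta>0\}$ we have $\Ric_g-qf^{-1}\nabla^2f>K$.
\end{enumerate}
Then, for all small $\delta>0$, the closed hypersurface
\[
M_\delta:=\{(x,y)\in B\times\R^{q+1}\mid|y|^2=\delta^2\theta(x)\}
\]
has $\Ric>K$. The projection $M_\delta\to D$ is $1$-Lipschitz, and the density of the image of $m_{M_\delta}$ converges uniformly to the normalization of $f^q$ as $\delta\to0$. Moreover, $M_\delta$ converges in the measured Gromov--Hausdorff sense to $D$ with its length distance and this limit measure. If $D$ is diffeomorphic to a closed ball, then $M_\delta$ is diffeomorphic to the standard sphere.
\end{lem}

\begin{proof}
The hypersurface is smooth by (1). Let $\delta\le1$, $\hat g:=g+\delta^2df^2$, and $W:=(1+\delta^2|df|^2)^{1/2}$. Then
\begin{equation}\label{fW}
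(fW)^2=\theta+\delta^2|d\theta|^2/4.
\end{equation}

We first work near $\partial D$. We have $df^2=d\theta^2/(4\theta)$. By (1), there is $c>0$ such that, on a collar of $\partial D$,
\[
-f\nabla^2f=df^2-\tfrac12\nabla^2\theta\ge c(g+df^2)\ge c\,\hat g.
\]
The sphere directions are principal directions of $M_\delta$ with curvature $1/(\delta fW)$. On their orthogonal complement, the second fundamental form is $-\delta W^{-1}\nabla^2f\ge c\delta(fW)^{-1}\hat g$. All principal curvatures are thus positive over the collar, and the Gauss equation gives
\[
\Ric\ge c(fW)^{-2}-C,
\]
where $C$ depends only on the curvature of $g$ on $D$. This extends to $\theta=0$ by continuity. By \eqref{fW}, we get $\Ric>K$ over a fixed smaller collar for all small $\delta$.

Over the rest of $D$, the metric is the warped product $\hat g+\delta^2f^2g_{S^q}$, and $\hat g\to g$ smoothly. Its Ricci tensor has no mixed terms. It equals $\Ric_{\hat g}-qf^{-1}\nabla^2_{\hat g}f$ on horizontal vectors and $(q-1)(\delta f)^{-2}+O(1)$ on unit vertical vectors. By (2), it exceeds $K$ for small $\delta$.

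The projected volume has density proportional to $f^qW$, which converges uniformly to $f^q$ by \eqref{fW}. The fibers have diameter $O(\delta)$, and $\hat g\to g$ on compact subsets of the interior of $D$. A point near $\partial D$ is joined to such a subset by a short normal segment on which $f$ is monotone, and lifting this segment adds only $O(\delta)$ to its length. This proves the convergence.

Finally, if $D$ is identified with a Euclidean unit ball, then $\theta$ is a smooth positive multiple of $1-|x|^2$. Rescaling $y$ identifies $M_\delta$ with the unit sphere.
\end{proof}

Observe that if $f=e^{-\phi/q}$, then the tensor in condition (2) is $\Ric^q_{g,\phi}$.

\begin{proof}[Proof of Theorem \ref{sphere}]
By scaling, it suffices to obtain $\Ric>1$. Let $B$ be the open unit ball of $\R^3$ with the Euclidean metric $g$. Put
\begin{equation}\label{start}
q:=n-3\ge2,\qquad\phi:=v:=-\frac q2\log(1-|x|^2).
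\end{equation}
A direct computation gives
\[
\nabla^2v\ge\Ric^q_{g,\phi}=\frac{q}{1-|x|^2}\,g+\frac{q}{(1-|x|^2)^2}\,x\otimes x\ge2g.
\]
So Proposition \ref{dense} applies with $K=1$, $\kappa=-1$, and $\ep=1/2$. Denote the resulting triples by $(\tilde g_i,\phi_i,v_i)$, and let $\nu_i$ be the normalization of $e^{-\phi_i}\vol_{\tilde g_i}$. These measures converge to a measure $\nu$ on $\bar B$ that satisfies the hypotheses of Corollary \ref{zeros}. Along a subsequence, $(\bar B,d_{\tilde g_i},\nu_i)$ converges to $X=(\bar B,d',\nu)$, where $d'$ is bi-Lipschitz equivalent to the Euclidean distance. Hence
\begin{equation}\label{infinite}
\Lambda(X)=\Lambda(\bar B,|\cdot|,\nu)=+\infty.
\end{equation}

Near $\partial B$, the metric $\tilde g_i$ is Euclidean and $\theta_i:=e^{-2\phi_i/q}$ equals $1-|x|^2$. Extend both to $\R^3$ by these formulas. By Lemma \ref{close}, each $(\bar B,d_{\tilde g_i},\nu_i)$ is a limit of smooth metrics on $S^{3+q}=S^n$ with $\Ric>1$. A diagonal sequence converges to $X$.
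\end{proof}

\begin{proof}[Proof of Corollary \ref{milman}]
The first assertion follows from (G2). By (G1), it remains to see that each source has its measure-preserving $1$-Lipschitz images in a fixed Gaussian pyramid. For Gaussian spaces this is the definition, and for the Wiener space see \cite[Corollary 1.10]{GSV}.

The unit sphere is the image of a box under the Lipschitz map given by spherical coordinates. These coordinates are independent. One is uniform, and is a Lipschitz image of $\gamma^1$ through the Gaussian distribution function. The others have densities proportional to $\sin^k$ with $k\ge1$, and are Lipschitz images of $\gamma^1$ by \cite{Caf}. Thus the unit sphere has finite Gaussian constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
The set in question is the complement of the closed sets $\G_1,\G_2,\dots$, so we only need to prove that it is dense. Let $M$ be a closed manifold with $\Ric>K$. Taking its product with a small round $3$-sphere, we may assume $\dim M\ge3$. Apply Theorem \ref{weighted} with $\phi=0$, $q=2$, and $\kappa$ sufficiently negative. By Lemma \ref{close} with $\theta=e^{-\phi_i}$, the resulting weighted manifolds lie in $\mathcal R_K$. So does their limit $X$, which is as close to $M$ as we wish.
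\end{proof}

\section{Application: high-dimensional spheres}

\subsection{Products and metric transformations}
The obstruction of Section 3 lives at small scales. Taking products makes it visible at every fixed scale.

\begin{prop}\label{product}
Let $\lambda>0$ and $\eta\in(0,1)$. Let $\nu$ be a probability measure on the closed unit ball of $\R^3$ with $(\R^3,|\cdot|,\nu)\notin\G_{2\lambda}$. Then there is an integer $k$ with the following property. If an mm-space $M$ has a $1$-Lipschitz map $\pi\colon M\to(\R^3)^k$ with $\pi_*m_M\le3\nu^{\otimes k}$, then
\[
\square(M,F(\G_1))\ge1-\eta
\]
for every continuous nondecreasing metric preserving function $F$ with $F(1)\le\lambda$.
\end{prop}

\begin{proof}
Since $\G_{2\lambda}$ is closed, there is $\omega>0$ such that
\begin{equation}\label{omega}
W_1(T_*\gamma^N,\nu)\ge\omega
\end{equation}
for all $N$ and all $2\lambda$-Lipschitz maps $T\colon\R^N\to\R^3$. Here $W_1$ is the Wasserstein distance. We assume that $\square(M,F(\G_1))<1-\eta$ and derive an upper bound for $k$.

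By \eqref{FG}, we have $\square(M,Y)<1-\eta$ for some $Y\prec F(\Gamma_1^N)$. Subadditivity and monotonicity give $F(s)\le\lambda(s+1)$. The definition of $\square$ provides a coupling of $m_Y$ and $m_M$, which we glue to the map $\R^N\to Y$. We obtain a coupling $\Pi$ of $\gamma^N$ and $m_M$ and a closed set $A\subset\R^N\times M$ such that $\Pi(A)\ge\eta$ and
\[
|\pi(z)-\pi(z')|\le\lambda|x-x'|+\lambda+1\qquad\text{for }(x,z),(x',z')\in A.
\]

Put $R:=1+1/\lambda$. Choose a maximal subset of $A$ whose first coordinates are at mutual distance at least $R$. On this subset, $x\mapsto\pi(z)$ is $2\lambda$-Lipschitz. By Kirszbraun's theorem it extends to a $2\lambda$-Lipschitz map $\Theta=(\Theta_1,\dots,\Theta_k)\colon\R^N\to(\R^3)^k$. Maximality gives
\begin{equation}\label{coarse}
|\Theta(x)-\pi(z)|\le4\lambda R\qquad\text{for }(x,z)\in A.
\end{equation}

By \eqref{omega} and Kantorovich duality, there are $1$-Lipschitz functions $\psi_j$ on $\R^3$ with $\int\psi_j\,d\nu=0$ and $\int\psi_j\circ\Theta_j\,d\gamma^N\ge\omega$. The function $\psi(y):=k^{-1}\sum_j\psi_j(y_j)$ is $k^{-1/2}$-Lipschitz, and $a:=\int\psi\circ\Theta\,d\gamma^N\ge\omega$. The Gaussian Poincar\'e inequality and the bound $\int\psi_j^2\,d\nu\le1$ give, respectively,
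\[
\int(\psi\circ\Theta-a)^2\,d\gamma^N\le\frac{4\lambda^2}k,\qquad
\int(\psi\circ\pi)^2\,dm_M\le3\int\psi^2\,d\nu^{\otimes k}\le\frac3k.
\]
By \eqref{coarse}, we have $a\le|\psi(\Theta(x))-a|+|\psi(\pi(z))|+4\lambda R/\sqrt k$ on $A$. Averaging over $A$ with respect to $\Pi$, we get
\[
\omega\sqrt k\le\frac{2\lambda+\sqrt3}\eta+4(\lambda+1).
\]
Any $k$ that violates this inequality has the required property.
\end{proof}

\subsection{Spheres far from the transformed Gaussian pyramids}

\begin{proof}[Proof of Theorem \ref{high}]
Fix $\lambda>0$ and $\eta\in(0,1)$. We use the triples $(\tilde g_i,\phi_i,v_i)$ on the ball $B$ and the measures $\nu_i$ from the proof of Theorem \ref{sphere} for $S^5$. By \eqref{infinite} and (G2), we can fix $i$ with $(\bar B,|\cdot|,\nu_i)\notin\G_{2\lambda}$. Let $k$ be given by Proposition \ref{product} for $\nu_i$.

Equip $B^k$ with the product $g$ of the metrics $\tilde g_i$, and put
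\[
\Phi(x):=\sum_{j=1}^k\phi_i(x_j),\qquad V(x):=\sum_{j=1}^kv_i(x_j).
\]
Then $\Ric_g+\nabla^2\Phi>1$, and $\nu_i^{\otimes k}$ is the normalization of $e^{-\Phi}\vol_g$. By \eqref{start} and Proposition \ref{dense}, the function $V$ is nonnegative and proper, and $\nabla^2V>0$. All its critical points are nondegenerate minima. Since $B^k$ is connected, Morse theory shows that there is exactly one, and that the sublevel sets above the minimum are diffeomorphic to closed balls.

Choose $R$ with $\nu_i^{\otimes k}(\{V\le R\})\ge1/2$. Take a smooth convex nondecreasing function $\beta$ with $\beta=0$ on $(-\infty,R]$ and $\beta(R+1)=1$. For an integer $q\ge2$, put
\[
\theta:=e^{-2\Phi/q}(1-\beta\circ V).
\]
Then $D=\{\theta\ge0\}=\{V\le R+1\}$ is diffeomorphic to a closed ball and does not depend on $q$. Condition (1) of Lemma \ref{close} follows from $\nabla^2V>0$.

To verify condition (2), write $f=e^{-\Phi/q}f_0$, where $f_0:=(1-\beta\circ V)^{1/2}$, and let $\xi:=df_0/f_0$. Since $\beta\circ V$ is convex, we have $-f_0^{-1}\nabla^2f_0\ge\xi^2$. Therefore
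\begin{align*}
-qf^{-1}\nabla^2f&\ge q\,\xi^2+\xi\otimes d\Phi+d\Phi\otimes\xi+\nabla^2\Phi-\frac1q\,d\Phi^2\\
&=q\Bigl(\xi+\frac1q\,d\Phi\Bigr)^2+\nabla^2\Phi-\frac2q\,d\Phi^2.
\end{align*}
As $D$ is compact, condition (2) holds with $K=1$ for all sufficiently large $q$.

For each such $q$ and for small $\delta$, the manifold $M_\delta$ is diffeomorphic to $S^{3k+q}$ and has $\Ric>1$. Its projection $\pi$ to $(\R^3)^k$ is $1$-Lipschitz, because $\tilde g_i$ is at least the Euclidean metric. We have $f^q\le e^{-\Phi}$, with equality on $\{V\le R\}$. By the uniform convergence of densities in Lemma \ref{close}, it follows that $\pi_*m_{M_\delta}\le3\nu_i^{\otimes k}$ for small $\delta$. Proposition \ref{product} now gives
\[
\square(M_\delta,F(\G_1))\ge1-\eta\qquad\text{whenever }F(1)\le\lambda.
\]

Thus, for each integer $j\ge2$, there is $n_j$ such that every $S^n$ with $n\ge n_j$ carries such a metric for $\lambda=j$ and $\eta=1/j$. We may assume that $n_j$ is strictly increasing. Let $h_n$ be that metric for $n_j\le n<n_{j+1}$, and the unit round metric for $n<n_2$. Every $F$ satisfies $F(1)\le j$ for all large $j$, and the theorem follows.
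\end{proof}

\begin{thebibliography}{99}

\bibitem{A} S.~Aryan, \emph{Spectral obstructions to contracting transport maps on curved spaces}, arXiv:2605.24705.

\bibitem{AHZ} S.~Aryan, B.-X.~Han, and Z.-N.~Zhu, \emph{Contracting transport maps on Riemannian manifolds}, arXiv:2607.27711.

\bibitem{BL} D.~Bakry and M.~Ledoux, \emph{L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator}, Invent. Math. \textbf{123} (1996), 259--281.

\bibitem{BLVZ} A.~Bj\"orner, L.~Lov\'asz, S.~T.~Vre\'cica, and R.~T.~\v Zivaljevi\'c, \emph{Chessboard complexes and matching complexes}, J. London Math. Soc. (2) \textbf{49} (1994), 25--39.

\bibitem{CSUY} S.~L.~Cacciatori, T.~Shioya, P.~Ursino, and S.~Yokota, \emph{Gaussian pyramid limits of high-dimensional classical groups}, arXiv:2612.03419.

\bibitem{Caf} L.~A.~Caffarelli, \emph{Monotonicity properties of optimal transportation and the FKG and related inequalities}, Comm. Math. Phys. \textbf{214} (2000), 547--563.

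\bibitem{Dold} A.~Dold, \emph{Simple proofs of some Borsuk--Ulam results}, Contemp. Math. \textbf{19} (1983), 65--69.

\bibitem{DM} W.~Dudarov and D.~Mikulincer, \emph{Geometric obstructions to Lipschitz transport between weighted Hessian $\mathrm{CD}(\kappa,\infty)$ manifolds}, arXiv:2606.11085.

\bibitem{FMS} M.~Fathi, D.~Mikulincer, and Y.~Shenfeld, \emph{Transportation onto log-Lipschitz perturbations}, arXiv:2305.03786.

\bibitem{GSV} N.~Gigli, K.~Suzuki, and S.~Vincini, \emph{Pyramids and extended metric measure spaces}, arXiv:2607.26626.

\bibitem{Grmv} M.~Gromov, \emph{Metric structures for Riemannian and non-Riemannian spaces}, Birkh\"auser, 1999.

\bibitem{Gw} M.~Gromov, \emph{Isoperimetry of waists and concentration of maps}, Geom. Funct. Anal. \textbf{13} (2003), 178--215.

\bibitem{HNW} E.~Hupp, A.~Naber, and K.-H.~Wang, \emph{Lower Ricci curvature and nonexistence of manifold structure}, arXiv:2308.03909.

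\bibitem{K} D.~Kazukawa, \emph{Convergence of metric transformed spaces}, arXiv preprint, August 2020.

\bibitem{Lo} W.~L\"ohr, \emph{Equivalence of Gromov--Prohorov- and Gromov's $\underline\square_\lambda$-metric on the space of metric measure spaces}, Electron. Commun. Probab. \textbf{18} (2013), no.~17.

\bibitem{Mat} J.~Matou\v sek, \emph{Using the Borsuk--Ulam theorem}, Springer, 2003.

\bibitem{MS} D.~Mikulincer and Y.~Shenfeld, \emph{The Brownian transport map}, arXiv:2111.11521.

\bibitem{Mil} E.~Milman, \emph{Spectral estimates, contractions and hypercontractivity}, J. Spectr. Theory \textbf{8} (2018), 669--714.

\bibitem{MMG} T.~Shioya, \emph{Metric measure geometry}, IRMA Lect. Math. Theor. Phys., vol.~25, European Mathematical Society, 2016.

\bibitem{ST} T.~Shioya and A.~Takatsu, \emph{High-dimensional metric-measure limit of Stiefel and flag manifolds}, Math. Z. \textbf{290} (2018), 873--907.

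\bibitem{Zh} S.~Zhou, \emph{Examples of Ricci limit spaces with infinite holes}, arXiv:2404.00619.

\bibitem{ZV} R.~T.~\v Zivaljevi\'c and S.~T.~Vre\'cica, \emph{The colored Tverberg's problem and complexes of injective functions}, J. Combin. Theory Ser. A \textbf{61} (1992), 309--318.

\end{thebibliography}

\end{document}
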